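\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lefschetz properties and disjoint simplices]{Lefschetz properties and disjoint simplices\\ in geometric hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study families of $(d-1)$-simplices that are spanned by $n$ points in general position in $\RR^d$ and contain no $k$ pairwise disjoint members.
Akiyama and Alon conjectured in 1989 that such a family has $O(n^{d-1})$ members when $d$ and $k$ are fixed.
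Beyond the plane, this was known only for $d=3$ and $k=2$, and the general upper bound was $O(n^{d-1/k^{d-1}})$.
We prove the conjecture for $k=2$ in every dimension, with the asymptotically sharp bound $\binom{n}{d-1}$, by establishing a Lefschetz property for a quotient of the Stanley--Reisner ring.
For arbitrary $k$, we prove the bound $k^{C}n^{d-1+\eps}$ for every $\eps>0$, where $C$ depends only on $d$ and $\eps$.
Thus the conjectured exponent is correct for all $d$ and $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 2$, and let $P\subset\RR^d$ be a finite set in \emph{general position}, meaning that any $d+1$ or fewer of its points are affinely independent.
A \emph{geometric $d$-hypergraph} on $P$ is a family $H$ of $d$-element subsets of $P$.
We call its members \emph{simplices}, and we call two of them \emph{disjoint} if their convex hulls do not meet.
For $k\geq2$, let $\ex_d(k,n)$ be the largest size of a geometric $d$-hypergraph on $n$ points without $k$ pairwise disjoint simplices.
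The family of all simplices through one point shows that $\ex_d(k,n)\geq\binom{n-1}{d-1}$.
Akiyama and Alon \cite{AA} used the ham sandwich theorem to prove
$$\ex_d(k,n)=O\big(n^{d-1/k^{d-1}}\big),$$
and they conjectured that $\ex_d(k,n)=\Theta(n^{d-1})$ for all fixed $d$ and $k$.

In the plane, this is a classical topic.
The bound $\ex_2(2,n)\leq n$ goes back to Hopf and Pannwitz \cite{HP} and Erd\H{o}s \cite{Er}.
Pach and T\"or\H{o}csik \cite{PT} proved the planar conjecture for every $k$ by means of Dilworth's theorem, and T\'oth \cite{To} lowered their bound to $O(k^2n)$.
In higher dimensions, Suk \cite{Su} proved $\ex_3(2,n)=\Theta(n^2)$.
We know of no other case with $d\geq3$ in which the exponent of $n$ has been determined.
In this paper, we determine it in all cases.

Our bounds compare the number of simplices with the number of their facets.
A \emph{ridge} of $H$ is a $(d-1)$-element subset of a simplex of $H$, and $\partial H$ denotes the set of ridges.
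Let $\Delta_H$ be the abstract simplicial complex generated by $H$, let $\FF[\Delta_H]$ be its Stanley--Reisner ring over a field $\FF$, and set
$$A(H)=\FF[\Delta_H]/(x_v^2:v\in P).$$
The graded pieces $A(H)_{d-1}$ and $A(H)_d$ have monomial bases indexed by $\partial H$ and $H$, respectively.
Our first result settles the case $k=2$.

\begin{theorem}
\label{thm:main1}
Let $\mathrm{char}(\FF)=0$, and let $H$ be a geometric $d$-hypergraph on $P$ without two disjoint simplices.
Then, for $w=\sum_{v\in P}x_v$, the map
$$\times w:A(H)_{d-1}\to A(H)_d$$
is surjective.
In particular, $|H|\leq|\partial H|$, and
$$\binom{n-1}{d-1}\leq\ex_d(2,n)\leq\binom{n}{d-1}.$$
\end{theorem}

The two bounds agree asymptotically for fixed $d$, and the upper one is attained for $n=2d-1$ by the family of all $d$-subsets.
Simplices with a common vertex are never disjoint, so the theorem contains Katona's inequality $|H|\leq|\partial H|$ for intersecting set systems \cite{Ka}.

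Our second result applies to every $k$.

\begin{theorem}
\label{thm:main2}
For every $d\geq2$ and $\eps>0$, there is a constant $C$ with the following property.
If $k\geq 2$ and $H$ is a geometric $d$-hypergraph on $n$ points without $k$ pairwise disjoint simplices, then
$$|H|\leq k^{C}n^{\eps}\,|\partial H|\leq k^{C}n^{d-1+\eps}.$$
Consequently, $\ex_d(k,n)=n^{d-1+o(1)}$ for all fixed $d$ and $k$.
\end{theorem}

Since $C$ is independent of $k$, it also follows that, for $\alpha>0$ and large $n$, any $n^{d-1+\alpha}$ simplices on $n$ points include $n^{\beta}$ pairwise disjoint ones, where $\beta=\beta(d,\alpha)>0$.

The algebraic setting of Theorem \ref{thm:main1} is suggested by the work of Cook, Juhnke-Kubitzke, Murai and Nevo \cite{CJMN} on Lefschetz properties of balanced $3$-polytopes.
They divide a Stanley--Reisner ring by linear forms that respect a coloring of the vertices, and they tie the surjectivity of a multiplication map to a Laman-type count, that is, a count required of all induced subcomplexes.
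They then use this hereditary count in an induction, where a complex either splits into smaller pieces with little overlap or admits a reduction that preserves the count \cite[Lemma 4.1 and Theorem 4.6]{CJMN}.
Theorem \ref{thm:main1} is a surjectivity statement of this kind, and in the balanced case it concerns their colored system of parameters (Corollary \ref{cor:colored}).
The proof of Theorem \ref{thm:main2} loosely resembles their induction: we pass to a balanced hypergraph satisfying a hereditary count that prevents it from splitting, and then eliminate the colors one at a time.
This produces a hyperplane with a constant fraction of all simplices on each side (Theorem \ref{thm:cut}).

Several further ingredients have well-known precedents.
Bounding a set system by the rank of an inclusion matrix is a method of Frankl and F\"uredi \cite{FF} and Frankl and Pach \cite{FP}.
Passing to a subfamily that maximizes a normalized density goes back to Erd\H{o}s and Simonovits \cite{ES}.
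Our Lemma \ref{lem:net} is a relative of the weak $\eps$-net theorem of Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK}.
The proofs below do not rely on any of these results.

For $d\geq3$ and $k\geq3$, we are unable to remove the factor $n^\eps$, so the exact form of the Akiyama--Alon conjecture remains open in that range.
Our theorems suggest the following stronger form of it.

\begin{conjecture}
For all $d$ and $k$, there is a constant $C$ such that $|H|\leq C|\partial H|$ for every geometric $d$-hypergraph $H$ without $k$ pairwise disjoint simplices.
\end{conjecture}

Section \ref{sect:prel} fixes notation for colorings and for the dual hyperplane arrangement.
We prove Theorem \ref{thm:main1} in Section \ref{sect:Lefschetz} and Theorem \ref{thm:main2} in Section \ref{sect:critical}.

\section{Preliminaries}\label{sect:prel}

From now on, $P\subset\RR^d$ is a set of $n\geq d$ points in general position, and a \emph{hypergraph} is a geometric $d$-hypergraph on $P$.

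\subsection{Hypergraphs and colorings}

For a hypergraph $H$ and $\tau\subseteq P$, we write
$$H_\tau=\{\sigma\in H:\tau\subseteq\sigma\}.$$
We call $H$ \emph{balanced} if it is equipped with a coloring $\kappa:P\to[d]=\{1,\dots,d\}$ such that each simplex of $H$ has one vertex of each color.
In this case, $\sigma_i$ is the vertex of $\sigma$ of color $i$, and $\sigma_J=\{\sigma_i:i\in J\}$ for $J\subseteq[d]$.
Every ridge of a balanced hypergraph misses exactly one color.

\begin{lemma}
\label{lem:coloring}
Every hypergraph $H$ contains a balanced hypergraph with at least $d!\,d^{-d}|H|$ simplices.
\end{lemma}

\begin{proof}
Under a uniformly random coloring of $P$, a given simplex receives all $d$ colors with probability $d!\,d^{-d}$.
\end{proof}

\subsection{The dual arrangement}

After a rotation, we may assume that no hyperplane spanned by $P$ is parallel to the last coordinate axis.
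Let $E$ be a second copy of $\RR^d$.
To $y\in E$ we associate the hyperplane
$$h_y=\{x\in\RR^d:x_d=y_1x_1+\cdots+y_{d-1}x_{d-1}+y_d\}.$$
For $v\in P$, let $\ell_v(y)$ be the signed height of $v$ above $h_y$, measured along the last axis.
Then $\ell_v$ is an affine function on $E$.
If $\ell_v(y)>0$ for all $v\in\sigma$ and $\ell_v(y)<0$ for all $v\in\sigma'$, then $h_y$ separates $\sigma$ from $\sigma'$, so these simplices are disjoint.

\begin{definition}
An affine subspace $F\subseteq E$ of dimension $j$ is \emph{generic} if
\begin{itemize}
\item[(i)] for every $j$-subset $\tau\subseteq P$, the functions $\ell_v$ with $v\in\tau$ form an affine coordinate system on $F$, and
\item[(ii)] no $j+1$ of the functions $\ell_v$ have a common zero in $F$.
\end{itemize}
For a $j$-subset $\tau$, we write $y_F(\tau)$ for the common zero in $F$ of the functions $\ell_v$ with $v\in\tau$.
For a $(j-1)$-subset $\pi$, the common zeros in $F$ form a line $L_F(\pi)$.
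\end{definition}

By our assumptions on $P$, the space $E$ is generic.
On a generic subspace $F$, no $\ell_v$ vanishes identically, and the points $y_F(\tau)$ are pairwise distinct.

\begin{lemma}
\label{lem:generic}
Let $F$ be generic of dimension $j\geq1$.
There is an affine function $\xi:F\to\RR$ that is non-constant on every line $L_F(\pi)$ and takes distinct values at the points $y_F(\tau)$.
If $a\in\RR$ is not one of these values, then $F'=\{y\in F:\xi(y)=a\}$ is generic.
\end{lemma}

\begin{proof}
The linear part of $\xi$ only has to avoid finitely many proper subspaces.
Each line $L_F(\pi)$ meets $F'$ in exactly one point.
Thus the affine map $(\ell_v)_{v\in\pi}:F'\to\RR^{j-1}$ has a fiber consisting of one point, and so it is bijective.
This is (i) for $F'$.
Condition (ii) holds because $F'$ contains no point $y_F(\tau)$.
\end{proof}

\begin{lemma}
\label{lem:orthants}
If $X\subset\RR^j$ is finite and meets each of the $2^j$ open orthants, then the convex hull of $X$ contains the origin.
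\end{lemma}

\begin{proof}
Otherwise, some linear form is negative on $X$.
But the form is non-negative on an orthant whose signs agree with those of its coefficients.
\end{proof}

\section{Lefschetz properties of intersecting hypergraphs}\label{sect:Lefschetz}

In this section, $\mathrm{char}(\FF)=0$.
For $\rho\in\partial H$, multiplication by $w$ sends the monomial $\prod_{v\in\rho}x_v$ to the sum of the monomials of the simplices in $H_\rho$.
Hence $\times w:A(H)_{d-1}\to A(H)_d$ is surjective if and only if the zero function is the only $z:H\to\FF$ that satisfies
\begin{equation}
\label{eq:stress}
\sum_{\sigma\in H_\rho}z(\sigma)=0\qquad\text{for all }\rho\in\partial H.
\end{equation}
For any function $z:H\to\FF$ and any $S\subseteq P$, we set
$$z[S]=\sum_{\sigma\in H,\ \sigma\subseteq S}z(\sigma).$$

\begin{lemma}
\label{lem:complement}
If $z$ satisfies \eqref{eq:stress}, then $z[P\setminus S]=(-1)^dz[S]$ for every $S\subseteq P$.
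\end{lemma}

\begin{proof}
Let $\tau\subseteq P$ with $|\tau|<d$.
Each simplex containing $\tau$ has exactly $d-|\tau|$ ridges containing $\tau$.
Adding the equations \eqref{eq:stress} over all ridges $\rho\supseteq\tau$ and dividing by $d-|\tau|$, we get $\sum_{\sigma\in H_\tau}z(\sigma)=0$.
Therefore, by inclusion--exclusion,
$$z[P\setminus S]=\sum_{\sigma\in H}z(\sigma)\sum_{\tau\subseteq\sigma\cap S}(-1)^{|\tau|}
=\sum_{\tau\subseteq S}(-1)^{|\tau|}\sum_{\sigma\in H_\tau}z(\sigma)=(-1)^dz[S].\qedhere$$
\end{proof}

\begin{lemma}
\label{lem:recover}
For any $z:H\to\FF$, any $\sigma\in H$ and any $S\subseteq P\setminus\sigma$, we have
$$z(\sigma)=\sum_{T\subseteq\sigma}(-1)^{d-|T|}z[S\cup T].$$
\end{lemma}

\begin{proof}
Only simplices $\sigma'\subseteq S\cup\sigma$ contribute to the right-hand side.
The coefficient of $z(\sigma')$ is the sum of $(-1)^{d-|T|}$ over all $T$ with $\sigma'\cap\sigma\subseteq T\subseteq\sigma$.
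This sum is $1$ if $\sigma'=\sigma$, and it is $0$ otherwise.
\end{proof}

These two identities give our first theorem.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $z$ satisfy \eqref{eq:stress}.
Call $S\subseteq P$ \emph{separable} if some hyperplane has $S$ strictly on one side and $P\setminus S$ strictly on the other.
Since $H$ has no two disjoint simplices, one of these two sets contains no simplex of $H$.
By Lemma \ref{lem:complement}, it follows that $z[S]=0$ for every separable $S$.

Fix $\sigma\in H$, and let $S=\{v\in P:\ell_v(y_E(\sigma))>0\}$.
In a small neighborhood of $y_E(\sigma)$, each $\ell_v$ with $v\notin\sigma$ has a constant non-zero sign, while the functions $\ell_v$ with $v\in\sigma$ realize all sign patterns.
So $S\cup T$ is separable for every $T\subseteq\sigma$, and Lemma \ref{lem:recover} gives $z(\sigma)=0$.
Thus $\times w$ is surjective, and comparing dimensions yields $|H|\leq|\partial H|\leq\binom{n}{d-1}$.
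\end{proof}

For a balanced hypergraph $H$, let $\Theta=(\theta_1,\dots,\theta_d)$ with $\theta_i=\sum_{\kappa(v)=i}x_v$ be the colored system of parameters for $\FF[\Delta_H]$, as in \cite{St,CJMN}.

\begin{corollary}
\label{cor:colored}
If $H$ is balanced and $(\FF[\Delta_H]/\Theta\FF[\Delta_H])_d\neq0$, then $H$ has two disjoint simplices.
\end{corollary}

\begin{proof}
In $\FF[\Delta_H]$, we have $x_v^2=x_v\theta_{\kappa(v)}$ and $w=\theta_1+\cdots+\theta_d$.
Hence the ring $\FF[\Delta_H]/\Theta\FF[\Delta_H]$ is a quotient of $A(H)/wA(H)$, and Theorem \ref{thm:main1} applies.
\end{proof}

\section{Critical balanced hypergraphs}\label{sect:critical}

We now turn to Theorem \ref{thm:main2}.
Throughout this section, we fix $d\geq2$ and $0<\eps<1$.

To find many disjoint simplices by recursion, we would like a hyperplane with a constant fraction of $H$ on each side.
A large ratio $|H|/|\partial H|$ does not guarantee this.

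\begin{example}
\label{ex:band}
Let $P$ be the vertex set of a regular $n$-gon with $n$ even, let $1\leq r<n/2$, and let $H$ consist of all pairs at cyclic distance at least $n/2-r$.
Then $|H|>r|\partial H|$.
However, every line has a side with at most $n/2$ points of $P$.
These points are consecutive, so they span at most $\binom{r+1}{2}$ members of $H$.
\end{example}

When $r$ is much smaller than $n$, this hypergraph can be cut into small pieces that share few ridges.
The next definition excludes such behavior.

\begin{definition}
A non-empty hypergraph $H$ is \emph{critical} if
\begin{equation}
\label{eq:critical}
\frac{|\partial G|}{|\partial H|}\geq\left(\frac{|G|}{|H|}\right)^{1-\eps}\qquad\text{for all }G\subseteq H.
\end{equation}
\end{definition}

We will use criticality only through the following consequence.

\begin{lemma}
\label{lem:split}
Let $H$ be critical, and let $G_1,\dots,G_m\subseteq H$ satisfy $|G_i|\leq\delta|H|$ for all $i$.
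If each ridge of $H$ lies in at most $M$ of the sets $\partial G_i$, then
$$|G_1|+\cdots+|G_m|\leq M\delta^\eps|H|.$$
\end{lemma}

\begin{proof}
By \eqref{eq:critical}, we have
$$\frac{|G_i|}{|H|}\leq\delta^\eps\left(\frac{|G_i|}{|H|}\right)^{1-\eps}\leq\delta^\eps\,\frac{|\partial G_i|}{|\partial H|}.$$
Now sum over $i$, and use $\sum_i|\partial G_i|\leq M|\partial H|$.
\end{proof}

For a simplex $\sigma$ of a balanced hypergraph and $s\in\{+1,-1\}^d$, we call
$$O_s(\sigma)=\{y\in E:s_i\ell_{\sigma_i}(y)>0\text{ for all }i\in[d]\}$$
an \emph{orthant} of $\sigma$.
We show that, on any subspace, a bounded number of points pierces the orthants of most simplices.

\begin{lemma}
\label{lem:net}
For every $0<\eta\leq1$, there is a number $B=B(d,\eps,\eta)\geq1$ with the following property.
If $H$ is critical and balanced and $F\subseteq E$ is an affine subspace, then there is a set $N\subseteq F$ with $|N|\leq B$ such that, for all but at most $\eta|H|$ simplices $\sigma\in H$, every orthant of $\sigma$ that meets $F$ also meets $N$.
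\end{lemma}

\begin{proof}
We use induction on $\dim F$, for all $\eta$ simultaneously.
If $F$ is a point, take $N=F$.
Otherwise, fix a non-constant affine function $\xi$ on $F$, and define $\delta$ by
$$2\cdot 8^d\,\delta^\eps=\eta/2.$$
Fix $s\in\{+1,-1\}^d$, and let $G$ be the set of all $\sigma\in H$ with $O_s(\sigma)\cap F\neq\emptyset$.

\smallskip
\noindent\textbf{Claim.}
There is a set $A_s\subset\RR$ with $|A_s|\leq1/\delta$ such that, for all but at most $2\cdot4^d\delta^\eps|H|$ simplices $\sigma\in G$, the set $O_s(\sigma)\cap F$ contains a point $y$ with $\xi(y)\in A_s$.
\smallskip

To prove the claim, choose a closed simplex $K\subseteq F$ of full dimension whose relative interior meets $O_s(\sigma)$ for every $\sigma\in G$.
For $\sigma\in G$, the polytope
$$\Pi_\sigma=\{y\in K:s_i\ell_{\sigma_i}(y)\geq0\text{ for all }i\in[d]\}$$
has full dimension in $F$.
None of the functions $\ell_{\sigma_i}$ vanishes identically on $F$, so the relative interior of $\Pi_\sigma$ lies in $O_s(\sigma)$.
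Let $I_\sigma$ be the image of this relative interior under $\xi$.
It is a non-empty bounded open interval with closure $\xi(\Pi_\sigma)$.

Let $b_1\leq\cdots\leq b_{|G|}$ be the right endpoints of these intervals, and set $m=\lfloor\delta|H|\rfloor+1$.
Choose $\gamma>0$ smaller than every positive difference between two endpoints of the intervals, and let
$$A_s=\{b_{tm}-\gamma:1\leq t\leq|G|/m\}.$$
Then $|A_s|\leq1/\delta$.
An interval that avoids $A_s$ has none of the numbers $b_{tm}$ as its right endpoint.
So, for each component $U$ of $\RR\setminus A_s$, the set
$$G(U)=\{\sigma\in G:I_\sigma\subseteq U\}$$
has at most $m-1\leq\delta|H|$ elements.

For a ridge $\rho$, consider the $d-1$ equations $\ell_v=0$ with $v\in\rho$, together with the at most $d+1$ equations of the facets of $K$.
Let $X_\rho$ be the set of points that are the unique solution in $F$ of some subset of these equations.
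Then $|X_\rho|\leq4^d$.
Suppose that $\sigma=\rho\cup\{v\}$ lies in $G(U)$.
As $\ell_v$ does not vanish identically on $\Pi_\sigma$, it is non-zero at some vertex of $\Pi_\sigma$.
A vertex is the unique solution of the constraints that are tight at it, so this vertex belongs to $X_\rho$.
Hence the closure of $U$ meets $\xi(X_\rho)$.
A real number lies in the closure of at most two components, so $\rho$ lies in at most $2\cdot4^d$ of the sets $\partial G(U)$.
The claim now follows from Lemma \ref{lem:split}.

Let $A$ be the union of the $2^d$ sets $A_s$.
Then $|A|\leq2^d/\delta$, and the claim has at most $\eta|H|/2$ exceptional simplices in total.
For each $a\in A$, apply the induction hypothesis to $\{y\in F:\xi(y)=a\}$, with $\eta\delta/2^{d+1}$ in place of $\eta$.
This creates at most $\eta|H|/2$ further exceptions.
The union $N$ of the resulting sets has the required property, and its size is bounded in terms of $d$, $\eps$ and $\eta$.
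\end{proof}

The next definition describes the intermediate stages of the elimination of colors.
Here $J$ is the set of colors that have not been eliminated yet.

\begin{definition}
\label{def:frame}
Let $H$ be balanced, let $0\leq j\leq d$, and let $c>0$.
A \emph{$(j,c)$-frame} of $H$ consists of a set $J\subseteq[d]$ with $|J|=j$, a generic subspace $F\subseteq E$ of dimension $j$, a convex set $D\subseteq F$, and two hypergraphs $H^+,H^-\subseteq H$, such that
\begin{itemize}
\item[(i)] $y_F(\sigma_J)\in D$ for all $\sigma\in H^+\cup H^-$;
\item[(ii)] for $i\notin J$, the function $\ell_{\sigma_i}$ is positive on $D$ if $\sigma\in H^+$, and negative on $D$ if $\sigma\in H^-$;
\item[(iii)] $\sum_\tau\min\{|H^+_\tau|,|H^-_\tau|\}\geq c|H|$, where $\tau$ ranges over the $j$-subsets of $P$ with color set $J$.
\end{itemize}
\end{definition}

Taking $J=[d]$, $D=F=E$ and $H^+=H^-=H$ gives a $(d,1)$-frame.
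The main step of the proof is the following reduction.

\begin{lemma}
\label{lem:descent}
For every $0<c\leq1$, there is a number $c'=c'(d,\eps,c)$ with $0<c'\leq c$ and the following property.
Let $H$ be critical and balanced with $|\partial H|\leq c'|H|$.
If $H$ has a $(j,c)$-frame with $j\geq1$, then it has a $(j-1,c')$-frame.
\end{lemma}

\begin{proof}
Define $\delta$ by $2(2\delta)^\eps=c/2$, and set
$$c_1=\frac{c\,\delta}{2d},\qquad q=B(d,\eps,c_1/4)^{2^d},\qquad c'=\frac{c_1}{2q^3}.$$
Note that $c'\leq\min\{c,\delta\}$.
Let $(J,F,D,H^+,H^-)$ be a $(j,c)$-frame.
After deleting simplices, we may assume that $|H^+_\tau|=|H^-_\tau|$ for every $j$-subset $\tau$ with color set $J$.
Call this number the \emph{weight} of $\tau$, and let $T$ be the set of all $\tau$ of positive weight.
The total weight of $T$ is $|H^+|$, which lies between $c|H|$ and $|H|$.
If $v\in\tau$, then $\sigma\mapsto\sigma\setminus\{v\}$ is an injection $H_\tau\to\partial H$.
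So every weight is at most $|\partial H|\leq\delta|H|$.

\smallskip
\noindent\textbf{Step 1: Choosing a color and a hyperplane of $F$.}
Take $\xi$ as in Lemma \ref{lem:generic}, and write $\xi(\tau)=\xi(y_F(\tau))$.
Run through $T$ in increasing order of $\xi$, and make a cut whenever the weight collected since the last cut reaches $\delta|H|$.
This gives a set $A\subset\RR$ with $|A|\leq1/\delta$ such that, for each component $U$ of $\RR\setminus A$, the elements $\tau\in T$ with $\xi(\tau)\in U$ have total weight at most $2\delta|H|$.
We may choose $A$ to avoid the values of $\xi$ at all points $y_F(\cdot)$.

Let $i\in J$ and $\tau\in T$.
Write $\tau=\pi\cup\{v\}$, where $v$ has color $i$.
On the line $L_F(\pi)$, the function $\ell_v$ is a non-zero multiple of $\xi-\xi(\tau)$.
Divide $T$ into \emph{$i$-classes} according to $\pi$ and to the sign of this multiple.
Thus each $\pi$ belongs to at most two $i$-classes.
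In each $i$-class, choose a \emph{median}, that is, an element $\tau^*$ such that the elements with $\xi\leq\xi(\tau^*)$, and also those with $\xi\geq\xi(\tau^*)$, carry at least half of the weight of the class.
Let $m_i(\tau)$ be the value of $\xi$ at the median of the $i$-class of $\tau$.

For a component $U$ of $\RR\setminus A$, let $G(U)$ be the set of all $\sigma\in H^+$ such that $U$ contains $\xi(\sigma_J)$ and all the numbers $m_i(\sigma_J)$ with $i\in J$.
Then $|G(U)|\leq2\delta|H|$.
Consider a ridge $\rho$, let $i$ be its missing color, and let $\sigma$ range over $H^+_\rho$.
If $i\notin J$, then $\xi(\sigma_J)$ is constant.
If $i\in J$, then $m_i(\sigma_J)$ takes at most two values.
In both cases, $\rho$ lies in at most two of the sets $\partial G(U)$.
By Lemma \ref{lem:split},
$$\sum_U|G(U)|\leq2(2\delta)^\eps|H|=c|H|/2.$$
Hence the elements $\tau\in T$ for which some $a\in A$ lies between $\xi(\tau)$ and some $m_i(\tau)$ have total weight at least $c|H|/2$.
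There are at most $d/\delta$ pairs $(i,a)$.
So we can fix $i\in J$ and $a\in A$ such that
$$T_0=\{\tau\in T:a\text{ lies between }\xi(\tau)\text{ and }m_i(\tau)\}$$
has total weight at least $c_1|H|$.
Set
$$J'=J\setminus\{i\}\qquad\text{and}\qquad F'=\{y\in F:\xi(y)=a\}.$$
By Lemma \ref{lem:generic}, $F'$ is generic.
Below, $\pi$ always denotes a $(j-1)$-subset with color set $J'$, and $y'(\pi)=y_{F'}(\pi)$ is the point where $L_F(\pi)$ meets $F'$.

\smallskip
\noindent\textbf{Step 2: Obtaining both signs in color $i$.}
Define
\begin{align*}
G^+&=\{\sigma\in H^+:y'(\sigma_{J'})\in D\text{ and }\ell_{\sigma_i}(y'(\sigma_{J'}))>0\},\\
G^-&=\{\sigma\in H^-:y'(\sigma_{J'})\in D\text{ and }\ell_{\sigma_i}(y'(\sigma_{J'}))<0\}.
\end{align*}
Consider an $i$-class that meets $T_0$, and let $\pi$ be the common part of its elements.
The point $y'(\pi)$ lies between $y_F(\tau)$ and $y_F(\tau^*)$, where $\tau$ is an element of the class in $T_0$ and $\tau^*$ is the median.
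Since $D$ is convex, we get $y'(\pi)\in D$.

The number $a$ divides the class into two parts.
By the definition of an $i$-class, the elements $\pi\cup\{v\}$ of one part satisfy $\ell_v(y'(\pi))>0$, and those of the other part satisfy $\ell_v(y'(\pi))<0$.
The part without the median consists precisely of the elements of the class in $T_0$, and the part with the median has at least the same weight.
So the class contributes at least the weight of its elements in $T_0$ to each of $|G^+_\pi|$ and $|G^-_\pi|$.
Summing over the classes, we obtain
\begin{equation}
\label{eq:matched}
\sum_\pi\min\{|G^+_\pi|,|G^-_\pi|\}\geq c_1|H|.
\end{equation}

\smallskip
\noindent\textbf{Step 3: Making these signs constant on a convex set.}
Apply Lemma \ref{lem:net} to $H$ and $F'$ with $\eta=c_1/4$, and let $N\subseteq F'$ be the resulting set.
Delete the exceptional simplices from $G^+$ and from $G^-$.
Afterwards, the left-hand side of \eqref{eq:matched} is still at least $c_1|H|/2$.

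Let $\sigma\in G^+$ and $\pi=\sigma_{J'}$.
The functions $\ell_v$ with $v\in\pi$ are coordinates on $F'$ with origin $y'(\pi)$, and $\ell_{\sigma_i}$ is positive at this origin.
So, for each of the $2^{j-1}$ sign patterns, the points of $F'$ at which the coordinates have these signs and $\ell_{\sigma_i}$ is positive form a non-empty relatively open set.
No $\ell_v$ vanishes identically on $F'$, so this set meets an orthant of $\sigma$.
That orthant contains a point of $N$, which again has the prescribed signs and satisfies $\ell_{\sigma_i}>0$.
Choose one such point for each sign pattern, and let $Q^+(\sigma)$ be their convex hull.
Then $\ell_{\sigma_i}$ is positive on $Q^+(\sigma)$, and $y'(\pi)\in Q^+(\sigma)$ by Lemma \ref{lem:orthants}.
In the same way, each $\sigma\in G^-$ receives a polytope $Q^-(\sigma)$ that contains $y'(\sigma_{J'})$ and on which $\ell_{\sigma_i}$ is negative.

Each of these polytopes is the convex hull of $2^{j-1}$ points of $N$, so there are at most $q$ of them.
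Discard every $\pi$ for which $G^+_\pi$ or $G^-_\pi$ is empty, together with its simplices.
For each remaining $\pi$, keep only the simplices of $G^+_\pi$ with the most frequent polytope $Q^+(\sigma)$, and only those of $G^-_\pi$ with the most frequent polytope $Q^-(\sigma)$.
This divides each term of \eqref{eq:matched} by at most $q$, and it assigns a pair of polytopes to each $\pi$.
Finally, choose the pair $(Q^+,Q^-)$ with the largest contribution to the sum, and keep only those $\pi$ to which it is assigned.
The remaining hypergraphs $\widehat H^+\subseteq G^+$ and $\widehat H^-\subseteq G^-$ satisfy
$$\sum_\pi\min\{|\widehat H^+_\pi|,|\widehat H^-_\pi|\}\geq\frac{c_1}{2q^3}|H|=c'|H|.$$

Let $D'=D\cap Q^+\cap Q^-$, which is a convex subset of $F'$.
It contains $y'(\pi)$ for every $\pi$ that was kept.
Condition (ii) of Definition \ref{def:frame} holds on $D'$ for the colors outside $J$ because $D'\subseteq D$, and for the color $i$ because $D'\subseteq Q^+\cap Q^-$.
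Hence $(J',F',D',\widehat H^+,\widehat H^-)$ is a $(j-1,c')$-frame.
\end{proof}

Eliminating all the colors gives the hyperplane we were looking for.

\begin{theorem}
\label{thm:cut}
There is a number $c=c(d,\eps)$ with $0<c\leq1/2$ and the following property.
If $H$ is critical and balanced and $|\partial H|\leq c|H|$, then some hyperplane has at least $c|H|$ simplices of $H$ strictly on each of its two sides.
\end{theorem}

\begin{proof}
Let $c_d=1$, define $c_{j-1}=c'(d,\eps,c_j)$ for $j=d,\dots,1$, and set $c=\min\{c_0,1/2\}$.
Starting from the $(d,1)$-frame above and applying Lemma \ref{lem:descent} $d$ times, we obtain a $(0,c_0)$-frame.
In this frame, $J$ is empty and $F$ is a single point $y$.
By (iii), both $H^+$ and $H^-$ have at least $c|H|$ simplices.
By (i), we have $D=\{y\}$.
By (ii), the simplices of $H^+$ lie strictly above $h_y$, and those of $H^-$ lie strictly below it.
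\end{proof}

It remains to carry out the recursion.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $c$ be as in Theorem \ref{thm:cut}.
For a non-empty balanced hypergraph $H$, set
$$\lambda(H)=\max_{\emptyset\neq G\subseteq H}\frac{|G|^{1-\eps}}{|\partial G|}.$$
We prove by induction on $m\geq0$ that $H$ has $2^m$ pairwise disjoint simplices whenever $\lambda(H)\geq c^{-m}$.
This is trivial for $m=0$.

Let $m\geq1$, and let $G\subseteq H$ attain the maximum.
Then $G$ is critical, and
$$|G|/|\partial G|\geq\lambda(H)\geq1/c.$$
By Theorem \ref{thm:cut}, there are $G^+,G^-\subseteq G$, each with at least $c|G|$ simplices, that lie strictly on opposite sides of a hyperplane.
Since $\partial G^\pm\subseteq\partial G$, we have
$$\lambda(G^\pm)\geq\frac{(c|G|)^{1-\eps}}{|\partial G|}\geq c\,\lambda(H)\geq c^{-(m-1)}.$$
So each of $G^+$ and $G^-$ has $2^{m-1}$ pairwise disjoint simplices.
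The hyperplane separates these two collections, which completes the induction.

Now let $H$ be any non-empty hypergraph without $k$ pairwise disjoint simplices, and let $H'\subseteq H$ be given by Lemma \ref{lem:coloring}.
Set $m=\lceil\log_2k\rceil$, so that $m\leq2\log_2k$.
By the above, $\lambda(H')<c^{-m}$.
Using $|H'|\leq n^d$ and $d^d/d!\leq e^d\leq k^{2d}$, we conclude that
$$|H|\leq\frac{d^d}{d!}\,|H'|\leq\frac{d^d}{d!}\,c^{-m}\,|H'|^{\eps}\,|\partial H'|\leq k^{2d+2\log_2(1/c)}\,n^{d\eps}\,|\partial H|.$$
Replacing $\eps$ by $\eps/d$ gives the first inequality of the theorem, and the second follows from $|\partial H|\leq n^{d-1}$.
Together with $\ex_d(k,n)\geq\binom{n-1}{d-1}$, this shows that $\ex_d(k,n)=n^{d-1+o(1)}$.
\end{proof}

\begin{remark}
Theorems \ref{thm:main1} and \ref{thm:main2} also bound families of $r$-element subsets of $P\subset\RR^d$ for $2\leq r\leq d$, with $r$ in place of $d$.
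Indeed, a generic linear projection to $\RR^r$ preserves general position, and simplices with disjoint projections are disjoint.
\end{remark}

\end{document}
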